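# A fully justified Burnett hierarchy with an exact H-theorem for the hard sphere Boltzmann equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** This work concerns fluid models beyond Navier–Stokes order for a rarefied gas of hard spheres in a periodic box. For every $N\ge2$ we construct a local, Galilean invariant system of five conservation laws that is equivalent to the Chapman–Enskog expansion through order $\varepsilon^N$ and satisfies an exact H-theorem. The case $N=2$ is a stable form of the Burnett equations. Each system is consistent and is well-posed uniformly in the Knudsen number $\varepsilon$. After an initial layer, it approximates the nonlinear Boltzmann equation with error $O(\varepsilon^{N+1})$. For large data this holds as long as the Euler solution is smooth. At Mach number $O(\varepsilon)$ it holds for all times, provided that the Reynolds number is small or the flow is two-dimensional.

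## 1 Introduction

### 1.1 Presentation of the problem

We consider a gas of hard spheres governed by the Boltzmann equation with a small Knudsen number $\varepsilon$. The Chapman–Enskog method [CC] replaces the kinetic equation by a formal series of equations for five fields, the densities of mass, momentum and energy. Truncation after the terms of order $1,\varepsilon,\varepsilon^2,\varepsilon^3$ gives the Euler, Navier–Stokes–Fourier, Burnett and super-Burnett equations.

This hierarchy breaks down at the Burnett level. Constant states are unstable at short wavelengths, as Bobylev discovered [B1] (see [UVG] for hard spheres), and the second law of thermodynamics fails [CCM]. Finding the right continuation is a long-standing part of Hilbert's sixth problem [GK, SR].

Many repairs have been proposed. One can add higher derivatives [ZMC], resum the series [R], add unknowns [JS, ST], exchange time and space derivatives [S], or change the hydrodynamic variables [B2, B3]. For a nonlinear five-field model that agrees with the expansion through order $\varepsilon^N$, $N\ge2$, three questions remain.

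1. *(Entropy)* Does it obey an exact H-theorem?
2. *(Well-posedness)* Do its solutions exist on a time interval that does not shrink with $\varepsilon$?
3. *(Convergence)* Do they approximate solutions of the Boltzmann equation to order $\varepsilon^{N+1}$?

The closest results are the following. Bobylev [B4] proves error estimates at Burnett order for the *linearized* Boltzmann equation, and the nonlocal closures of [KK] are also linear. Baidoo and coauthors [BGHA, BAHA] derive a nonlinear fourth order closure with an entropy inequality, for which we know of no Cauchy theory or error estimate. For the nonlinear Boltzmann equation, closed fluid systems have been justified up to Navier–Stokes order [KMN, LYZ]. Hilbert expansions reach any order [C, L, Gu], but they are sequences of linear problems around a limit flow and do not form a closed system. To our knowledge, no model was known to answer all three questions, even for $N=2$.

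Our starting point comes from internal waves. Faced with the ill-posed two-layer Green–Naghdi system, Duchêne, Israwi and Talhouk [DIT] exploit the fact that a truncated expansion is determined only up to near-identity elliptic operators and terms below its accuracy. They use this freedom to obtain a symmetrizable system, which then serves as a bridge for justifying other models.

We use the same freedom twice. First we choose the unknown so that Boltzmann's entropy equals the equilibrium entropy, up to a divergence, at all orders. Then we choose the negligible terms so that the entropy production is an exact sum of squares.

*In this way we answer the three questions positively at every order $N\ge2$.*

Several ingredients have precedents. Removing the instability by a change of variables is Bobylev's idea. De Nardis and Doyon [DD] choose total derivative terms in the densities so that entropy grows up to the first dispersive order. Bhattacharyya [Bh] completes squares, order by order, in relativistic hydrodynamics. Our contribution is an exact identity for a finite local system, and the nonlinear theory that follows from it.

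### 1.2 Organization of the paper

Section 2 introduces the Boltzmann equation and Section 3 states the results. The model is built in Section 4. Sections 5 and 6 contain the linear analysis. Existence and stability are proved in Section 7, and convergence in Section 8. Appendix A collects estimates on the collision operator.

**Notations.** Constants $C,c>0$ never depend on $\varepsilon\in(0,1]$. A repeated index $j$ is summed from $1$ to $3$. We write $|\cdot|_{H^s}$ for norms on $\mathbb T^3$, $(\cdot,\cdot)$ for the $L^2$ product, $\Lambda_\varepsilon=(1-\varepsilon^2\Delta)^{1/2}$ and $\langle v\rangle=(1+|v|^2)^{1/2}$. The space $X^m_\ell$ has the norm
$$\|f\|_{m,\ell}=\int_{\mathbb R^3}\langle v\rangle^\ell\,|f(\cdot,v)|_{H^m}\,dv,$$
and $X^\infty=\bigcap X^m_\ell$.

A *differential polynomial of weight $k$* in a field $W$ is a finite sum of monomials $a(W)\,\partial^{\alpha_1}W\cdots\partial^{\alpha_n}W$. Here $a$ is smooth, $|\alpha_i|\ge1$, $\sum|\alpha_i|=k$, and component indices are omitted. We write $p\equiv q$ when $p-q$ is the divergence of a differential polynomial. *Isotropic* means equivariant under $O(3)$.

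## 2 The Boltzmann equation

For $x\in\mathbb T^3$ and $v\in\mathbb R^3$, the equation is
$$\partial_tf+v\cdot\nabla f=\frac1\varepsilon Q(f,f),\tag{2.1}$$
$$Q(f,g)=\frac12\iint|v-v_*|\,\big(f'g'_*+g'f'_*-fg_*-gf_*\big)\,d\sigma\,dv_* .$$
Here $d\sigma$ is the uniform probability on $\mathbb S^2$, and $v',v'_*=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma$. The primed terms form the gain part $Q^+$. With $\psi=(1,v,|v|^2/2)$ and $\mathsf m(f)=\int\psi f\,dv$, one has $\mathsf m(Q(f,g))=0$.

Fluid states $W=(\rho,\rho u,\frac12\rho|u|^2+\frac32\rho\theta)$, with $\rho,\theta>0$, form an open convex set $\mathcal O\subset\mathbb R^5$. We set
$$M_W=\frac{\rho\,e^{-|v-u|^2/2\theta}}{(2\pi\theta)^{3/2}},\qquad E_j(W)=\mathsf m(v_jM_W),\qquad \eta(W)=\int M_W\log M_W\,dv,$$
and $A_j=E_j'$, $V=\eta'$, $S=\eta''$. Then $1+\log M_W=V\cdot\psi$, the matrix $S$ is positive definite, and $SA_j$ is symmetric. We write $M'_W$ for the differential of $W\mapsto M_W$, and $M_\circ$ for the standard Gaussian.

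Define the Galilean matrix $\Gamma_u$ by $\psi(v+u)=\Gamma_u\psi(v)$. Differentiating $\log M_W$ gives the thermodynamic forces
$$\Xi_j:=\Gamma_u^{\top}\partial_jV=\Big(\partial_j\log(\rho\theta^{-3/2}),\ \frac{\partial_ju}{\theta},\ \frac{\partial_j\theta}{\theta^2}\Big).\tag{2.2}$$

Let $L_W=2Q(M_W,\cdot)=-\nu_W+K_W$, where $\nu_W=\int|v-v_*|M_W(v_*)\,dv_*$. Bold letters denote conjugation, as in $\mathbf L_W=M_W^{-1/2}L_WM_W^{1/2}$. We use two classical facts [G, Gl].

* The operator $\mathbf L_W$ is self-adjoint and nonpositive on $L^2(\mathbb R^3)$. It has a spectral gap, and its kernel is spanned by the components of $\sqrt{M_W}\psi$.
* For $M_W=M_\circ$, the operator $\mathbf K$ has a symmetric kernel satisfying
$$|\mathbf k(v,w)|\le C\big(|v-w|+|v-w|^{-1}\big)\exp\Big(-\frac{|v-w|^2}8-\frac{(|v|^2-|w|^2)^2}{8|v-w|^2}\Big).\tag{2.3}$$

Other Maxwellians reduce to $M_\circ$ by translation and dilation, uniformly for $W$ in compact sets. The same reduction applies to the next result, which we need only at very large times.

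**Theorem 2.1 (Briant, Merino-Aceituno, Mouhot [BMM, §2.3]).** *There is $m_0$ such that for $m\ge m_0$ and $\ell>2$ there are $\varepsilon_1,\delta_1,C>0$ with the following property. Let $\varepsilon\le\varepsilon_1$. Let $f^0\ge0$ have the same total mass, momentum and energy as $M_\circ$, with $\|f^0-M_\circ\|_{m,\ell}\le\delta_1\varepsilon$. Then (2.1) has a global nonnegative solution, and $\|f(t)-M_\circ\|_{m,\ell}\le C\|f^0-M_\circ\|_{m,\ell}$ for all $t\ge0$.*

## 3 Main results

Fix $N\ge2$. Our model is
$$\partial_tW+\nabla\cdot E(W)=\sum_{k=2}^{2N}\varepsilon^{k-1}\mathcal P_k[W],\tag{B$_N$}$$
and the distribution function is recovered as
$$F^N_\varepsilon[W]=M_W+\sum_{k=1}^N\varepsilon^kF_k[W].$$
The terms $\mathcal P_k$ and $F_k$ have weight $k$ and are given by a finite recursion in Section 4. Below, $\Omega$ denotes a compact convex subset of $\mathcal O$.

**Theorem 3.1 (Structure and consistency).**

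*(i) Each $\mathcal P_k$ is a divergence. The system is isotropic and Galilean invariant, $\mathcal P_2$ is the Navier–Stokes–Fourier term, and $\mathcal P_k$ does not depend on $N$ for $k\le N+1$.*

*(ii) There are vectors of differential polynomials $Y_k$ and $\Phi_\varepsilon$ such that every smooth solution satisfies*
$$\partial_t\eta(W)+\nabla\cdot\Phi_\varepsilon[W]=-\frac1\varepsilon\Big|\sum_{k=1}^N\varepsilon^kY_k[W]\Big|^2-\varepsilon^{2N-1}|\nabla^{N-1}\Xi|^2.\tag{3.1}$$

*(iii) Given $m,\ell$, there is $s$ with the following property. If a solution takes values in $\Omega$ and $|\nabla W|_{H^s}\le\lambda(t)\le\lambda_0$, then $F^{N+1}_\varepsilon[W]$ solves (2.1) up to a remainder bounded by $C\varepsilon^{N+1}\lambda(t)$ in $X^m_\ell$.*

**Theorem 3.2 (Existence and uniqueness).** *For every $\varepsilon\in(0,1]$ and $W^0\in C^\infty(\mathbb T^3;\Omega)$, system (B$_N$) has a unique maximal smooth solution. If $s\ge4N+6$ and $|\nabla W^0|_{H^{s-1}}\le\delta\le\delta_0$, the solution exists on $[0,T/\delta]$ and satisfies $|\nabla W|_{H^{s-1}}\le C\delta$ there. The constants $T,C$ depend only on $N,s,\Omega,\delta_0$.*

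**Theorem 3.3 (Stability).** *Let $s\in\mathbb N$. Let $W_1$ solve (B$_N$), and let $W_2$ solve it up to a remainder $r$. Assume that both take values in $\Omega$ and that $|\nabla W_i|_{H^{s+3N+2}}\le\lambda(t)\le\lambda_0$. Then*
$$|(W_1-W_2)(t)|_{H^s}\le Ce^{C\int_0^t\lambda}\Big(|(W_1-W_2)(0)|_{H^s}+\int_0^t|r|_{H^s}\Big).$$

**Theorem 3.4 (Global existence).** *Let $\bar U\in\mathcal O$, $s\ge4N+6$ and $R>0$. There are $\delta=\delta(\bar U,N)>0$ and $\varepsilon_0>0$ with the following property. Let $\varepsilon\le\varepsilon_0$, and let $W^0$ be smooth with $|W^0-\bar U|_{H^s}\le R\varepsilon$. Assume either that $|W^0-\bar U|_{H^1}\le\delta\varepsilon$, or that $W^0$ is independent of $x_3$. Then the solution is global, and*
$$|W(t)-\bar W|_{H^s}\le C\varepsilon e^{-c\varepsilon t},$$
*where $\bar W$ is the mean of $W^0$.*

The main result compares the model with the kinetic equation. The data need no preparation.

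**Theorem 3.5 (Convergence).** *Let $m\ge2$, $\ell\ge3$, $U^0\in C^\infty(\mathbb T^3;\mathcal O)$ and $g^0\in X^\infty$, with $f^0=M_{U^0}+\varepsilon g^0\ge0$. Consider one of the following cases.*

*(a) $\mathcal I=[0,T]$, and the Euler equations have a smooth $\mathcal O$-valued solution on $\mathcal I$ with datum $U^0$.*

*(b) $\mathcal I=[0,\infty)$, $U^0$ is constant, and $|\mathsf m(g^0)|_{H^1}$ is below a threshold depending on $U^0,N,m,\ell$.*

*(c) $\mathcal I=[0,\infty)$, $U^0$ is constant, and $g^0$ is independent of $x_3$, of any size.*

*There are smooth functions $w_1=\mathsf m(g^0),w_2,w_3,\dots$, depending only on $U^0$ and $g^0$, such that the following holds for small $\varepsilon$. Equation (2.1) has a unique nonnegative solution $f\in L^\infty(\mathcal I;X^m_\ell)$ with datum $f^0$. The solution $W$ of (B$_N$) with datum $U^0+\sum_{n=1}^N\varepsilon^nw_n$ exists on $\mathcal I$. Finally,*
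$$\big\|f(t)-F^N_\varepsilon[W(t)]\big\|_{m,\ell}\le C\big(\varepsilon^{N+1}+\varepsilon e^{-ct/\varepsilon}\big)\qquad\text{for all }t\in\mathcal I.\tag{3.2}$$

Case (c) allows any Reynolds number, and includes sound waves long after they have steepened.

**Remark 3.6.** The system has order $2N$, so our Burnett equations have order four. The unknown $W$ differs from the physical moments by a divergence of size $\varepsilon^2$, and its mass flux has a non-convective part of that size. We do not treat walls or strong shocks.

As in [DIT], the model can be used to justify others.

**Proposition 3.7.** *In the setting of Theorem 3.5, let $\tilde W$ take values in $\Omega$ and solve (B$_N$) on $\mathcal I$ up to a remainder $r$. Assume that $|\nabla\tilde W|_{H^{m+4N+2}}$ is bounded in $L^1\cap L^\infty(\mathcal I)$, uniformly in $\varepsilon$. Then (3.2) holds for $\tilde W$, with the additional error*
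$$C\Big(|\tilde W(0)-W(0)|_{H^{m+N}}+\int_{\mathcal I}|r|_{H^{m+N}}\Big).$$

## 4 Construction of the model

### 4.1 The Chapman–Enskog expansion in an arbitrary frame

Let $\mathcal G$ be the algebra of smooth functions $\phi$ on $\mathbb R^3$ such that $|\partial^\beta\phi(v)|\le C_{\beta,a}e^{a|v|^2}$ for all $\beta$ and all $a>0$. We use three families of expressions of weight $k$.

* $\mathcal A_k$ consists of the differential polynomials in $(\rho,u,\theta)$ whose coefficients depend only on $(\rho,\theta)$. These are the Galilean invariant ones.
* $\mathcal V_k=\Gamma_u\mathcal A_k^5$ consists of the Galilean covariant vectors.
* $\mathcal F_k$ consists of the finite sums of terms $p\,M_W\,\phi\big((v-u)/\sqrt\theta\big)$, with $p\in\mathcal A_k$ and $\phi\in\mathcal G$.

The chain rule shows that $\partial_j$ preserves each family and raises the weight by one. A variation of $W$ has the form $\Gamma_u(\delta\rho,\rho\,\delta u,\frac32\delta(\rho\theta))$. Hence
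$$\mathsf m(\mathcal F_k)\subset\mathcal V_k,\qquad M'_W\mathcal V_k\subset\mathcal F_k,\qquad \mathsf m\circ M'_W=\mathrm{Id}.$$
By the homogeneity of $Q$ and Lemma A.1, $Q(\mathcal F_i,\mathcal F_k)\subset\mathcal F_{i+k}$, and $L_W$ is a bijection on $\mathcal F_k\cap\ker\mathsf m$.

Given a vector $\mathcal N_k$ of differential polynomials, let $d_k$ denote differentiation along $\partial_tW=\mathcal N_k[W]$. It commutes with $\partial_j$. If $\mathcal N_k\in\mathcal V_k$, then $d_k$ preserves the three families and raises the weight by $k$.

The Euler term $\mathcal N_1=-\nabla\cdot E(W)$ is not covariant, but $\mathcal N_1+u\cdot\nabla W\in\mathcal V_1$. Therefore $d_1+u\cdot\nabla$ preserves the families. Writing $v=u+(v-u)$, we see that $d_1+v\cdot\nabla$ maps $\mathcal F_k$ into $\mathcal F_{k+1}$.

We look for formal series $F=\sum_{k\ge0}\varepsilon^kF_k$, with $F_0=M_W$, and $\varepsilon\partial_t=\sum_{k\ge1}\varepsilon^kd_k$ that solve (2.1). At order $\varepsilon^k$ the equation is
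$$L_WF_k=M'_W\mathcal N_k+T_k,\qquad T_k=v\cdot\nabla F_{k-1}+\sum_{i=1}^{k-1}\big(d_{k-i}F_i-Q(F_i,F_{k-i})\big).\tag{4.1}$$
It is solvable exactly when $\mathcal N_k=-\mathsf m(T_k)$. For $k=1$ this is the Euler term, and the right side of (4.1) is $(d_1+v\cdot\nabla)M_W\in\mathcal F_1$. For $k\ge2$, induction gives $T_k\in\mathcal F_k$ and $\mathcal N_k\in\mathcal V_k$.

Equation (4.1) leaves $\mathsf m(F_k)$ free. We impose
$$\mathsf m(F_k)=\nabla\cdot\Sigma_k,\qquad\Sigma_k\in\mathcal V_{k-1}^3,\tag{4.2}$$
with $\Sigma_k$ isotropic and still to be chosen. Then $F_k\in\mathcal F_k$ and $\mathcal N_k$ are isotropic, and $\mathcal N_k$ is a divergence:
$$\mathcal N_k=-\nabla\cdot\Big(\mathsf m(vF_{k-1})+\sum_{i=1}^{k-1}d_{k-i}\Sigma_i\Big).$$

The choice $\Sigma_k=0$ is the classical expansion. Any other choice is conjugate to it by the formal change of unknown
$$U=\mathsf m(F)=W+\sum_k\varepsilon^k\nabla\cdot\Sigma_k[W].$$
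Indeed, when expressed in terms of $U$, the series $F$ solves the classical recursion, whose solution is unique.

### 4.2 The entropic frame

**Lemma 4.1.** *For every isotropic $h\in\mathcal A_k$, $k\ge1$, there is an isotropic $\Sigma[h]\in\mathcal V_{k-1}^3$ such that*
$$V\cdot(\nabla\cdot\Sigma[h])\equiv-h.$$

*Proof.* Each monomial of $h$ can be written $p\,\partial^\alpha\partial_jz$, where $z$ is a component of $(\rho,u,\theta)$. It is equivalent to $(-1)^{|\alpha|}(\partial^\alpha p)\,\partial_jz$. By (2.2), $\partial_jz$ is a combination of the components of $\Xi_j$ with coefficients in $\mathcal A_0$. Thus, for some $\hat\Sigma^j\in\mathcal A_{k-1}^5$,
$$h\equiv\Xi_j\cdot\hat\Sigma^j=\partial_jV\cdot\Gamma_u\hat\Sigma^j\equiv-V\cdot\partial_j(\Gamma_u\hat\Sigma^j).$$
Take for $\Sigma[h]$ the average of $(\Gamma_u\hat\Sigma^j)_j$ over $O(3)$. ∎

Write $F=M_W(1+\phi)$. Since $1+\log M_W=V\cdot\psi$,
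$$\int F\log F\,dv=\eta(W)+\sum_{k\ge1}\varepsilon^k\big(V\cdot\mathsf m(F_k)+h_k\big),$$
where $h_k$ is the coefficient of $\varepsilon^k$ in $\int M_W\big((1+\phi)\log(1+\phi)-\phi\big)dv$. The integrals converge because $\mathcal G$ is an algebra, and $h_k\in\mathcal A_k$.

The integrand is at least quadratic in $\phi$. Hence $h_1=0$, and $h_k$ involves only $F_1,\dots,F_{k-1}$. We may therefore close the recursion by setting $\Sigma_1=0$ and
$$\Sigma_k=\Sigma[h_k].$$
With this choice, at every order,
$$\int F\log F\,dv\equiv\eta(W).\tag{4.3}$$

For example, $h_2=a|e(u)|^2+b|\nabla\theta|^2$, where $e(u)$ is the traceless strain and $a,b>0$ are functions of $(\rho,\theta)$. We can take $\Sigma_2=\Gamma_u(0,a\theta e(u),b\theta^2\nabla\theta)$. In terms of the physical fields, the momentum of $W$ is then
$$\rho u-\varepsilon^2\nabla\cdot\big(a\theta e(u)\big)+O(\varepsilon^3).$$
This is the analogue of the operator $\mathfrak T$ of [DIT].

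We next show that the entropy production is a square. Put $\mathsf a=(1+\phi')(1+\phi'_*)$ and $\mathsf b=(1+\phi)(1+\phi_*)$. Boltzmann's symmetrization, applied to each coefficient, gives
$$-\int Q(F,F)\log F\,dv=\frac14\iiint|v-v_*|M_WM_{W*}\,(\mathsf a-\mathsf b)^2\Big(\int_0^1\frac{d\tau}{\mathsf b+\tau(\mathsf a-\mathsf b)}\Big)d\sigma\,dv_*\,dv .$$
The inner integral is a power series in $\mathsf a-1$ and $\mathsf b-1$ with constant term $1$, so it has a formal square root.

In the variables $(v-u)/\sqrt\theta$ and $(v_*-u)/\sqrt\theta$, the measure is $\rho^2\sqrt\theta$ times a fixed measure $\mathfrak m$. Therefore
$$-\int Q(F,F)\log F\,dv=\Big|\sum_{k\ge1}\varepsilon^kY_k\Big|^2_{L^2(\mathfrak m)},$$
where $Y_k$ is a finite sum of elements of $\mathcal A_k$ multiplied by fixed elements of $L^2(\mathfrak m)$. After choosing an orthonormal basis, we regard $Y_1,\dots,Y_N$ as vectors in one Euclidean space.

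Now multiply the formal Boltzmann equation by $1+\log F$ and integrate in $v$. The $d_k$ commute with divergences, so (4.3) yields
$$V\cdot\mathcal N_k\equiv-\sum_{i=1}^{k-1}Y_i\cdot Y_{k-i}.\tag{4.4}$$
Since $\Sigma_1=0$, the terms $F_1$ and $\mathcal N_2$ are the classical ones. With the viscosity $\mu>0$ and the heat conductivity $\kappa>0$,
$$|Y_1|^2=\frac{2\mu}\theta|e(u)|^2+\frac\kappa{\theta^2}|\nabla\theta|^2.\tag{4.5}$$

### 4.3 Our new model

Truncating the equation would destroy the square, so we truncate its root. Define
$$\mathcal Y_\varepsilon=\Big(\sum_{k=1}^N\varepsilon^kY_k,\ \varepsilon^N\nabla^{N-1}\Xi\Big),\qquad|\mathcal Y_\varepsilon|^2=\sum_{k=2}^{2N}\varepsilon^kD_k,$$
so that $D_k\in\mathcal A_k$ is isotropic. Set
$$\mathcal P_k=\mathcal N_k\quad(2\le k\le N+1),\qquad\mathcal P_k=\nabla\cdot\Sigma[D_k]\quad(N+2\le k\le2N).$$

*Proof of Theorem 3.1.* Each $\mathcal P_k$ is an isotropic divergence and belongs to $\mathcal V_k$. This gives (i).

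Since $2N>N+1$, we have $D_k=\sum_{i=1}^{k-1}Y_i\cdot Y_{k-i}$ for $k\le N+1$. Hence (4.4) and Lemma 4.1 give
$$V\cdot\mathcal P_k\equiv-D_k\qquad\text{for all }2\le k\le2N.\tag{4.6}$$
Together with $V\cdot\nabla\cdot E(W)=\nabla\cdot(u\eta)$, this proves (ii).

For (iii), insert $F^{N+1}_\varepsilon[W]$ in (2.1) multiplied by $\varepsilon$. The terms of weight at most $N+1$ cancel by (4.1). Finitely many terms remain, each in $\varepsilon^k\mathcal F_k$ with $k\ge N+2$. Each contains a derivative of $W$ and has uniform Gaussian decay in $v$. ∎

**Remark 4.2.** For $N\ge3$ the change of unknown cannot be avoided. In the physical variables, a system that agrees with the expansion up to $O(\varepsilon^4)$ satisfies
$$\frac d{dt}\int\eta=\int\Big(\frac{\Pi:\nabla u}\theta+\frac{q\cdot\nabla\theta}{\theta^2}\Big)+O(\varepsilon^4),$$
where $q$ is the heat flux and $\Pi=-2\varepsilon\mu e(u)+\varepsilon^2\Pi_2+O(\varepsilon^3)$ is the stress. For a gas at rest with $\theta=1$, $\rho\Pi_2$ is a nonzero multiple of the traceless Hessian of $\log\rho$ [CC]. Choose $\rho$ with $\nabla\cdot\Pi_2\ne0$, and take $u=-\varepsilon\gamma\nabla\cdot\Pi_2$. The right side becomes $\varepsilon^3\big(\gamma|\nabla\cdot\Pi_2|_{L^2}^2+O(\gamma^2)\big)+O(\varepsilon^4)$. This is positive for small $\gamma>0$ and small $\varepsilon$.

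## 5 Preliminary results

Consider the monomials of $\sum_k\mathcal P_k$ and of $\mathcal Y_1$ that have exactly one differentiated factor. Write their sums as $\mathsf P(W,\partial)W$ and $\mathsf Y(W,\partial)W$. The operator $\mathsf P$ contains orders $2$ to $2N$, and $\mathsf Y$ contains orders $1$ to $N$.

**Lemma 5.1.** *For $W\in\Omega$, $\xi\in\mathbb R^3$ and $z\in\mathbb C^5$,*
$$\operatorname{Re}\big(\bar z\cdot S(W)\mathsf P(W,i\xi)z\big)=-|\mathsf Y(W,i\xi)z|^2.\tag{5.1}$$
*Moreover, $|\mathsf Y(W,\varepsilon\partial)w|\ge c|(\varepsilon\nabla)^Nw|$ pointwise for every smooth $w$.*

*Proof.* The $\mathcal P_k$ are divergences, so (4.6) gives, for every field $W$ and constant $\bar W$,
$$\int\big(V(W)-V(\bar W)\big)\cdot\sum_k\mathcal P_k[W]=-\int|\mathcal Y_1[W]|^2 .$$
Take $W=\bar W+\tau w$ and keep the terms of order $\tau^2$. Choosing Fourier modes for $w$ gives (5.1) on the dual lattice. Both sides are polynomials in $\xi$, so it holds everywhere.

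The last block of $\mathsf Y(W,\partial)w$ is $\Gamma_u^\top S\,\nabla^Nw$, and $\Gamma_u^\top S$ is invertible. This gives the lower bound. ∎

In particular, no constant state is unstable at any wavelength. For the long time analysis we also need decay of the density, which we obtain with a compensator as in [SK].

**Lemma 5.2.** *Let $\bar W\in\Omega$, $S=S(\bar W)$ and $B(\xi)=-i\xi_jA_j(\bar W)+\mathsf P(\bar W,i\xi)$. There are Hermitian matrices $Z(\xi)=\overline{Z(-\xi)}$ such that $\frac12S\le Z\le2S$, $|Z(\xi)-S|\le C|\xi|$, and*
$$\operatorname{Re}\big(\bar z\cdot Z(\xi)B(\xi)z\big)\le-c|\xi|^2\langle\xi\rangle^{2N-2}|z|^2 .$$

*Proof.* Let $(\hat\rho,\hat u,\hat\theta)$ be the linearized primitive variables of $z$, and differentiate along $z'=B(\xi)z$. For $|\xi|\le1$, (5.1) and (4.5) give
$$(\bar z\cdot Sz)'\le-c|\xi|^2(|\hat u|^2+|\hat\theta|^2)+C|\xi|^4|z|^2 .$$
Up to a common phase and terms $O(|\xi|^2|z|)$, the equations are $\hat\rho'=-i\rho\,\xi\cdot\hat u$ and $\hat u'=-i\xi(\theta\hat\rho/\rho+\hat\theta)$. So $q(z)=\operatorname{Re}(i\hat\rho\,\xi\cdot\overline{\hat u})$ satisfies
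$$q'\le-c|\xi|^2|\hat\rho|^2+C|\xi|^2(|\hat u|^2+|\hat\theta|^2)+C|\xi|^3|z|^2 .$$
For $|\xi|\le\xi_0$, define $\bar z\cdot Zz=\bar z\cdot Sz+\gamma q(z)$, choosing first $\gamma$ and then $\xi_0$ small. For $|\xi|>\xi_0$, take $Z=S$ and use $|\mathsf Y(\bar W,i\xi)z|\ge c|\xi|^N|z|$. ∎

## 6 Linear analysis

### 6.1 Energy estimates for the model

We call *$\lambda$-remainder* an operator $\mathcal B=\sum_{|\alpha|\le2N-1}b_\alpha(\varepsilon\partial)^\alpha$ with matrix coefficients satisfying $|b_\alpha|_{W^{N,\infty}}\le C\lambda$. Integrating by parts at most $N-1$ times and interpolating, we get for every $\gamma>0$
$$|(\mathcal Bw,w)|\le C\lambda|\Lambda_\varepsilon^Nw|_{L^2}|\Lambda_\varepsilon^{N-1}w|_{L^2}\le\lambda\big(\gamma|(\varepsilon\nabla)^Nw|_{L^2}^2+C_\gamma|w|_{L^2}^2\big).\tag{6.1}$$

**Lemma 6.1.** *Let $\underline W$ take values in $\Omega$, with $|\partial_t\underline W|_{L^\infty}+|\nabla\underline W|_{W^{3N,\infty}}\le C\lambda(t)$ and $\lambda\le\lambda_0$. Let $w$ be a finite family of smooth $\mathbb R^5$-valued functions such that*
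$$\partial_tw+A_j(\underline W)\partial_jw-\frac1\varepsilon\mathsf P(\underline W,\varepsilon\partial)w=\mathcal Bw+r,\tag{6.2}$$
*where $\mathcal B$ is a $\lambda$-remainder, which may couple the members of the family. Then*
$$|w(t)|_{L^2}\le C_\Omega\,e^{C\int_0^t\lambda}\Big(|w(0)|_{L^2}+\int_0^t|r|_{L^2}\Big),$$
*where $C_\Omega$ depends only on $\Omega$.*

*Proof.* Evaluate $S,\mathsf P,\mathsf Y$ at $(\underline W,\varepsilon\partial)$. Expand the differential operator
$$\mathcal C=\tfrac12\big(S\mathsf P+(S\mathsf P)^*\big)+\mathsf Y^*\mathsf Y$$
by the Leibniz rule. The terms in which no derivative falls on a coefficient cancel by (5.1). Every other term carries a factor $\varepsilon$ and a derivative of $\underline W$. Thus $\mathcal C/\varepsilon$ is a $\lambda$-remainder.

Take the product of (6.2) with $Sw$. The symmetry of $SA_j$, Lemma 5.1 and (6.1) give
$$\frac12\frac d{dt}(Sw,w)+\frac c\varepsilon|(\varepsilon\nabla)^Nw|_{L^2}^2\le\gamma\lambda|(\varepsilon\nabla)^Nw|_{L^2}^2+C_\gamma\lambda|w|_{L^2}^2+(Sr,w).$$
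Choose $\gamma\lambda_0\le c$ and apply Gronwall's lemma. ∎

### 6.2 Energy estimates for the kinetic equation

We combine Caflisch's decomposition [C] with polynomial weights, in the spirit of [GMM]. Let $\ell\ge\ell_0(\Omega)$, as in Lemma A.2, and $T\le\varepsilon^{-2}$. Consider $f_a=M_W+\varepsilon G$ on $[0,T]$, with $W$ taking values in $\Omega$ and
$$|\partial_tW|_{L^\infty}+|\nabla W|_{H^{m+2}}+\|G\|_{m+2,\ell+1}\le\lambda(t)\le\lambda_0,\qquad\int_0^T\lambda\le\lambda_0 .\tag{6.3}$$
Set $\|R\|_{\mathbb X^m}=\sup_t\|R\|_{m,\ell}+\int_0^T\|R\|_{m,\ell+1}\,dt$.

**Lemma 6.2.** *For small $\varepsilon$, the problem*
$$\partial_tR+v\cdot\nabla R-\frac2\varepsilon Q(f_a,R)=r,\qquad R(0)=R^0,$$
*has a unique solution in $\mathbb X^m$, and*
$$\|R\|_{\mathbb X^m}\le C\varepsilon^{-3m-2}\Big(\|R^0\|_{m,\ell}+\int_0^T\|r\|_{m,\ell}\Big).$$

*Proof.* We start with $m=0$. Put $M=M_W$ and $\mathcal T=\partial_t+v\cdot\nabla$, and take $\varrho$ from Lemma A.2. We seek $R=h+\sqrt M g$, with $h(0)=R^0$, $g(0)=0$ and
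$$\begin{aligned}\mathcal Th+\frac{\nu_W}\varepsilon h&=\frac1\varepsilon K_W(1_{|v|>\varrho}h)+2Q(G,h+\sqrt Mg)-g\,\mathcal T\sqrt M+r,\\ \mathcal Tg-\frac1\varepsilon\mathbf L_Wg&=\frac1\varepsilon M^{-1/2}K_W(1_{|v|\le\varrho}h).\end{aligned}\tag{6.4}$$
By Cauchy–Schwarz, $\|\sqrt Mg\|_{0,\ell+1}\le C|g|_{L^2_{x,v}}$ and $\|g\,\mathcal T\sqrt M\|_{0,\ell}\le C\lambda|g|_{L^2_{x,v}}$.

For each $v$, transport is skew-adjoint in $L^2_x$, and $\mathbf L_W\le0$. So Lemma A.2 and (A.1) give
$$\frac d{dt}\|h\|_{0,\ell}+\frac{3\nu_0}{4\varepsilon}\|h\|_{0,\ell+1}\le C\lambda\big(\|h\|_{0,\ell+1}+|g|_{L^2_{x,v}}\big)+\|r\|_{0,\ell},$$
$$\frac d{dt}|g|_{L^2_{x,v}}\le\frac C\varepsilon\|h\|_{0,0}.$$
For small $\gamma$ and $\varepsilon$, the quantity $\mathcal E=\|h\|_{0,\ell}+\gamma|g|_{L^2_{x,v}}$ therefore satisfies
$$\mathcal E'+\frac{\nu_0}{4\varepsilon}\|h\|_{0,\ell+1}\le C\lambda\mathcal E+\|r\|_{0,\ell}.$$
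Gronwall's lemma gives the estimate with the constant $C(1+T)\le C\varepsilon^{-2}$.

To construct $(h,g)$, integrate $\mathcal T+\nu_W/\varepsilon$ along characteristics and iterate. For fixed $\varepsilon$, every other term is either bounded or at most half of the damping, so the iteration converges on short intervals. The same remark, applied to the equation for $R$, gives uniqueness.

Finally, $\partial^\alpha R$ solves the same equation with additional sources $\frac2\varepsilon Q(\partial^\beta f_a,\partial^{\alpha-\beta}R)$, $\beta\ne0$. One justifies this with difference quotients. By (A.1), these sources are bounded in $L^1_tX^0_\ell$ by $C\varepsilon^{-1}\|R\|_{\mathbb X^{|\alpha|-1}}$. Each derivative thus costs a factor $\varepsilon^{-3}$. ∎

**Lemma 6.3.** *Let $W\in\Omega$ and $\ell\ge\ell_0$. On functions of $v$ with $\mathsf m(R)=0$, the semigroup $e^{\tau L_W}$ decays exponentially in $L^1(\langle v\rangle^\ell dv)$, uniformly in $W$.*

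*Proof.* Use (6.4) with $\varepsilon=1$, $G=r=0$, and no dependence on $x$. Then $h$ decays exponentially. By the spectral gap, so does the component of $g$ orthogonal to $\ker\mathbf L_W$. The remaining component is determined by $\mathsf m(\sqrt Mg)=-\mathsf m(h)$. ∎

## 7 Proof of existence and stability

### 7.1 An a priori estimate

**Proposition 7.1.** *Let $s\ge4N+6$. Let $W$ be a smooth solution of (B$_N$) with values in $\Omega$ and $\lambda:=|\nabla W|_{H^{s-2}}\le\lambda_0$. Then*
$$|\nabla W(t)|_{H^{s-1}}\le C_{\Omega,s}\,e^{C\int_0^t\lambda}|\nabla W(0)|_{H^{s-1}} .$$

*Proof.* Apply $\partial^\beta$ to the equation, for $1\le|\beta|\le s$. We obtain monomials
$$\varepsilon^{k-1}a(W)\,\partial^{\alpha_1}W\cdots\partial^{\alpha_n}W,\qquad1\le k\le2N,\quad\textstyle\sum|\alpha_i|=k+|\beta| .$$
Those with $n=1$ form the left side of (6.2), with $\underline W=W$ and $w=\partial^\beta W$.

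Suppose $n\ge2$, and let $\alpha_1$ be the longest index. Then $|\alpha_1|\le s+k-1$, and the other indices have length at most $\lfloor s/2\rfloor+N$. So the monomial can be written
$$b\,(\varepsilon\partial)^\alpha\partial^{\beta'}W,\qquad|\alpha|\le k-1,\quad1\le|\beta'|\le s .$$
Since $\lfloor s/2\rfloor+2N+2\le s-1$, the Sobolev embedding gives $|b|_{W^{N,\infty}}\le C\lambda$. The equation gives $|\partial_tW|_{L^\infty}\le C\lambda$. Hence Lemma 6.1 applies to the family $(\partial^\beta W)_{1\le|\beta|\le s}$. ∎

### 7.2 Well-posedness

*Proof of Theorem 3.3.* Let $w=W_1-W_2$ and apply the mean value formula to each monomial. This gives (6.2) with $\underline W=W_1$ and source $-r$. Each coefficient of $\mathcal B$ is a sum of monomials containing a derivative of $W_1$ or $W_2$, of order at most $2N$.

Now apply $\partial^\beta$ for $|\beta|\le s$. In the commutators with $A_j\partial_j$ and $\varepsilon^{-1}\mathsf P$, one derivative falls on a coefficient. All the new terms therefore have the form $b(\varepsilon\partial)^\alpha\partial^{\beta'}w$, with $|\alpha|\le2N-1$, $|\beta'|\le s$ and $|b|_{W^{N,\infty}}\le C\lambda$. Lemma 6.1 concludes the proof. ∎

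*Proof of Theorem 3.2.* Derivatives of order $2N$ enter (B$_N$) linearly, with coefficients depending only on $W$. Letting $|\xi|\to\infty$ in Lemma 5.1 shows that the system is parabolic in the sense of Petrovskii. For fixed $\varepsilon$, the classical theory [E, Lu] gives a unique smooth solution. It continues as long as it stays in a compact subset of $\mathcal O$ and is bounded in $C^{2N+1}$.

Let $\Omega'\subset\mathcal O$ be a compact convex neighborhood of $\Omega$. Suppose that $W\in\Omega'$ and $|\nabla W|_{H^{s-1}}\le2C_{\Omega',s}\delta$ up to a time $t\le T/\delta$. Then $|W(t)-W^0|_{L^\infty}\le CT$, and Proposition 7.1 gives $|\nabla W(t)|_{H^{s-1}}\le C_{\Omega',s}e^{CT}\delta$. For small $T$ both assumptions are strictly improved, and continuity finishes the proof. ∎

### 7.3 Global existence

*Proof of Theorem 3.4.* By conservation, $w=W-\bar W$ has zero mean. We work as long as $|w|_{H^s}\le\gamma$, with $\gamma$ small and independent of $\varepsilon$. Let $B_\varepsilon$ and $Z_\varepsilon$ be the Fourier multipliers with symbols $B(\varepsilon\xi)$ and $Z(\varepsilon\xi)$. Then
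$$\partial_tw=\frac1\varepsilon B_\varepsilon w-\nabla\cdot\mathcal Q_0+\mathcal Q_1,\qquad\mathcal Q_0=E(W)-E(\bar W)-E'(\bar W)w .$$
Here $\mathcal Q_1$ is a sum of monomials $\varepsilon^{k-1}a(W)\partial^{\alpha_1}w\cdots\partial^{\alpha_n}w$ of weight $2\le k\le2N$, in which $n\ge2$ or $a(\bar W)=0$.

*Energy inequality.* Put $[w]_\sigma=|\Lambda_\varepsilon^{N-1}w|_{H^{\sigma+1}}$ for $0\le\sigma\le s$, and let $|\beta|\le\sigma$. Count derivatives as in Proposition 7.1. Each monomial of $\partial^\beta\mathcal Q_1$ has the form $\varepsilon b(\varepsilon\partial)^\alpha\partial^{\beta'}w$, with
$$|\alpha|\le2N-2,\qquad|\beta'|\le\sigma+2,\qquad|b|_{W^{N,\infty}}\le C|w|_{H^s}.$$
In the product with a test function $z$, move at most $N-1$ scaled derivatives and one plain derivative onto $bz$. This gives
$$|(\partial^\beta\mathcal Q_1,z)|\le C\gamma\varepsilon[w]_\sigma[z]_0 .\tag{7.1}$$
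Also $|\mathcal Q_0|_{H^\sigma}\le C|w|_{L^\infty}|w|_{H^\sigma}$, by Moser's inequality.

Set $\mathcal E_\sigma=\sum_{|\beta|\le\sigma}(Z_\varepsilon\partial^\beta w,\partial^\beta w)$, which is equivalent to $|w|^2_{H^\sigma}$. Lemma 5.2, the zero mean condition and (7.1) give, for small $\gamma$,
$$\mathcal E_\sigma'+c\varepsilon[w]_\sigma^2\le C|w|_{L^\infty}|w|_{H^\sigma}|w|_{H^{\sigma+1}}.\tag{7.2}$$
We claim that under either hypothesis
$$\int_0^t|w|_{H^2}^2\le C\varepsilon.\tag{7.3}$$

*Small data.* For $\sigma=1$, the right side of (7.2) is at most $C|w|_{H^1}|w|_{H^2}^2$. If $\delta$ is small, it is absorbed by the left side. Then $\mathcal E_1$ decreases, and integration gives (7.3).

*Two-dimensional data.* By uniqueness, $w$ stays independent of $x_3$. Here we use the H-theorem. Define
$$\tilde{\mathcal E}=2\int\big(\eta(W)-\eta(\bar W)\big)+\big((Z_\varepsilon-S)w,w\big),\qquad S=S(\bar W).$$
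Since $w$ is small and has zero mean, $\tilde{\mathcal E}$ is equivalent to $|w|_{L^2}^2$. By (3.1),
$$\tilde{\mathcal E}'=-\frac2\varepsilon|\mathcal Y_\varepsilon[W]|_{L^2}^2+2\big((Z_\varepsilon-S)w,\partial_tw\big).$$

In $L^2$, $\mathcal Y_\varepsilon[W]$ differs from $\mathsf Y(\bar W,\varepsilon\partial)w$ by $O(\gamma\varepsilon[w]_0)$. By (5.1), the first term is thus $\frac2\varepsilon(Sw,B_\varepsilon w)+O(\gamma\varepsilon[w]_0^2)$. In the second term, $\mathcal Q_1$ contributes $O(\gamma\varepsilon[w]_0^2)$ by (7.1). So does $\mathcal Q_0$, because $|(Z_\varepsilon-S)w|_{L^2}\le C\varepsilon|\nabla w|_{L^2}$.

Lemma 5.2 now gives $\tilde{\mathcal E}'+c\varepsilon[w]_0^2\le0$. Hence
$$|w|_{L^2}^2\le C\varepsilon^2,\qquad\int_0^t|w|_{H^1}^2\le C\varepsilon .$$
Insert Agmon's inequality $|w|_{L^\infty}^2\le C|w|_{L^2}|w|_{H^2}$ in (7.2) with $\sigma=1$. Young's inequality yields
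$$\mathcal E_1'+\frac c2\varepsilon|w|_{H^2}^2\le C\varepsilon^{-3}|w|_{L^2}^2|w|_{H^1}^2\,\mathcal E_1 .$$
The coefficient of $\mathcal E_1$ has bounded time integral. So $\mathcal E_1\le C\varepsilon^2$, and (7.3) follows.

*Conclusion.* For $\sigma=s$, (7.2) and Young's inequality give
$$\mathcal E_s'+c\varepsilon\mathcal E_s\le C\varepsilon^{-1}|w|_{H^2}^2\,\mathcal E_s .$$
By (7.3), $\mathcal E_s\le C\varepsilon^2e^{-c\varepsilon t}$. For small $\varepsilon$ this improves the bound $|w|_{H^s}\le\gamma$, so the solution is global. ∎

## 8 Full justification of the models

### 8.1 Stability of the Boltzmann equation

**Proposition 8.1.** *Let $m\ge2$ and $\ell\ge\max(\ell_0,3)$. Let $f_a$ satisfy (6.3) and solve (2.1) up to a remainder $r$. Let $f^0\ge0$, and assume*
$$\iota:=\|f^0-f_a(0)\|_{m,\ell}+\int_0^T\|r\|_{m,\ell}\le\varepsilon^{6m+6}.$$
*For small $\varepsilon$, equation (2.1) has a nonnegative solution on $[0,T]$ with datum $f^0$, and $\|f-f_a\|_{\mathbb X^m}\le C\varepsilon^{-3m-2}\iota$. It is unique among nonnegative solutions in $L^\infty_tX^2_3$.*

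*Proof.* The difference $R=f-f_a$ must solve the equation of Lemma 6.2 with source $\varepsilon^{-1}Q(R,R)-r$. By (A.1),
$$\int_0^T\|Q(R_1,R_2)\|_{m,\ell}\le C\|R_1\|_{\mathbb X^m}\|R_2\|_{\mathbb X^m}.$$
On a ball of radius $2C\varepsilon^{-3m-2}\iota$ in $\mathbb X^m$, the associated map has Lipschitz constant at most $C\varepsilon^{-6m-5}\iota\le C\varepsilon$. It preserves this ball and has a fixed point.

Write $f=f_+-f_-$. Then
$$\varepsilon(\partial_t+v\cdot\nabla)f_-\le2Q^+(f_+,f_-)-f_-\int|v-v_*|f_*\,dv_* .$$
Integrate against $\langle v\rangle^2$ and use the conservation of energy in collisions. The right side becomes
$$\iint|v-v_*|\,f_-\big(\langle v_*\rangle^2f_{+*}+\langle v\rangle^2f_{-*}\big)\,dv\,dv_*\le C\|f\|_{2,3}\int\langle v\rangle^2f_-\,dv .$$
Gronwall's lemma gives $f_-=0$. The same classical computation, applied to $|f-\tilde f|$ for two nonnegative solutions, gives uniqueness. ∎

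### 8.2 The initial layer

We follow the method of Grad [G] and Lachowicz [L], with $\tau=t/\varepsilon$. Let $\mathsf W$ be the formal power series solution of
$$\partial_\tau\mathsf W=\sum_{k\ge1}\varepsilon^k\mathcal N_k[\mathsf W],\qquad\mathsf W(0)=U^0+\sum_{n\ge1}\varepsilon^nw_n .$$
Expand $\sum_k\varepsilon^kF_k[\mathsf W]=\sum_n\varepsilon^na_n(\tau)$. Then $a_0=M_{U^0}$, and each $a_n$ is a polynomial in $\tau$ with coefficients in $X^\infty$. The difference $a_n-M'_{U^0}w_n$ depends only on $w_1,\dots,w_{n-1}$.

Set $I_0=0$, and define $I_n$ by
$$\begin{aligned}\partial_\tau I_n-L_{U^0}I_n&=r_n:=-v\cdot\nabla I_{n-1}+\sum_{0<i<n}Q(2a_i+I_i,I_{n-i}),\\ I_n(0)&=\delta_{n1}g^0-a_n(0).\end{aligned}\tag{8.1}$$

**Lemma 8.2.** *The $w_n$ can be chosen smooth, with $w_1=\mathsf m(g^0)$, so that every $I_n$ decays exponentially in $\tau$ in every $X^m_\ell$.*

*Proof.* Assume this for the indices below $n$. Then $r_n$ is known, and it decays by (A.1). We have $\partial_\tau\mathsf m(I_n)=\mathsf m(r_n)$, and $\mathsf m(I_n(0))$ equals $-w_n$ plus known terms. Choose $w_n$ so that
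$$\mathsf m(I_n(0))=-\int_0^\infty\mathsf m(r_n)\,d\tau .$$
Then $\mathsf m(I_n)$ decays with all its derivatives. For $n=1$, this choice is $w_1=\mathsf m(g^0)$.

Fix $x$. Suppose that $\partial_\tau I=L_{U^0}I+r$, and that both $r$ and $\mathsf m(I)$ decay. Apply Duhamel's formula and Lemma 6.3 to $I-M'_{U^0}\mathsf m(I)$. This shows that $I$ decays in $L^1(\langle v\rangle^\ell dv)$.

Use this for $I=\partial^\alpha I_n$, by induction on $|\alpha|$, adding the terms $2Q(\partial^\beta M_{U^0},\partial^{\alpha-\beta}I_n)$, $\beta\neq0$, to $r$. The bounds are uniform in $x$. The embedding $W^{m+2,1}(\mathbb T^3)\subset H^m$ and Fubini's theorem turn them into bounds in $X^m_\ell$. ∎

If $U^0$ and $g^0$ are independent of $x_3$, so are the $w_n$.

### 8.3 Convergence

*Proof of Theorem 3.5.* We may increase $m$ and $\ell$, so assume $m\ge m_0$ and $\ell\ge\ell_0$. Set $J=N+6m+6$, and fix $s$ large. Let $W_J$ solve (B$_J$) with datum $U^0+\sum_{n\le J}\varepsilon^nw_n$. This more accurate model is the bridge between $W$ and $f$.

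*Step 1: uniform bounds.* We claim that $W$ and $W_J$ exist on $\mathcal I$, stay in a fixed set $\Omega$, and satisfy
$$|\nabla W|_{H^s}+|\nabla W_J|_{H^s}\le\lambda(t),\qquad\sup_{\mathcal I}\lambda+\int_{\mathcal I}\lambda\le C.\tag{8.2}$$
In cases (b) and (c) this is Theorem 3.4, with $\lambda=C\varepsilon e^{-c\varepsilon t}$.

In case (a), let $U$ be the Euler solution. It solves (B$_N$) up to $O(\varepsilon)$. As long as $|W-U|_{H^{4N+6}}$ stays below a small constant, repeated use of Proposition 7.1 bounds $W$ in every Sobolev space. Theorem 3.3 then gives $|W-U|_{H^{4N+6}}\le C\varepsilon$. By continuity, this holds on all of $[0,T]$. The argument for $W_J$ is the same.

*Step 2: from $W$ to $W_J$.* The two models agree through weight $N+1$. So $W_J$ solves (B$_N$) up to a remainder $O(\varepsilon^{N+1}\lambda)$, and the data differ by $O(\varepsilon^{N+1})$. Theorem 3.3 and (8.2) give $|W-W_J|_{H^{m+N}}\le C\varepsilon^{N+1}$. Hence
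$$\big\|F^{J+1}_\varepsilon[W_J]-F^N_\varepsilon[W]\big\|_{m,\ell}\le C\varepsilon^{N+1}\qquad\text{on }\mathcal I.\tag{8.3}$$

*Step 3: from $W_J$ to $f$.* On $\mathcal I\cap[0,\varepsilon^{-2}]$, set
$$f_a=F^{J+1}_\varepsilon[W_J]+I,\qquad I=\sum_{n=1}^J\varepsilon^nI_n(t/\varepsilon).$$
It satisfies (6.3), with $\lambda$ replaced by $C(\lambda+e^{-ct/\varepsilon})$.

The time derivatives of $W_J$ that we need are bounded, and (B$_J$) agrees with the formal equation through weight $J+1$. Taylor's formula at $t=0$ therefore gives, in $X^m_{\ell+1}$,
$$F^{J+1}_\varepsilon[W_J](\varepsilon\tau)=\sum_{n=0}^J\varepsilon^na_n(\tau)+O\big(\varepsilon^{J+1}(1+\tau)^{J+1}\big).$$
By (8.1), it follows that $f_a(0)=f^0+O(\varepsilon^{J+1})$, and that
$$\frac1\varepsilon\Big(\partial_\tau I+\varepsilon v\cdot\nabla I-Q\big(2F^{J+1}_\varepsilon[W_J]+I,\,I\big)\Big)=O(\varepsilon^Je^{-c\tau}).$$
The rest of the remainder of $f_a$ is $O(\varepsilon^{J+1}\lambda)$, by Theorem 3.1(iii). Thus $\iota\le C\varepsilon^{J+1}$.

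Proposition 8.1 provides $f$, with $\|f-f_a\|_{m,\ell}\le C\varepsilon^{N+1}$. Since $\|I\|_{m,\ell}\le C\varepsilon e^{-ct/\varepsilon}$, (8.3) gives (3.2) for $t\le\varepsilon^{-2}$. This settles case (a).

*Step 4: late times in cases (b) and (c).* For $t\ge\varepsilon^{-2}$, Theorem 3.4 gives
$$F^N_\varepsilon[W(t)]=M_{\bar W}+O(e^{-c/\varepsilon}).$$
Hence $f(\varepsilon^{-2})=M_{\bar W}+O(\varepsilon^{N+1})$ in $X^m_\ell$. The constant Maxwellian $M_\infty$ with the same total mass, momentum and energy as $f(\varepsilon^{-2})$ is then within $C\varepsilon^{N+1}$ of both. Theorem 2.1 extends $f$ to all times, with $\|f(t)-M_\infty\|_{m,\ell}\le C\varepsilon^{N+1}$. This completes the proof of (3.2). ∎

*Proof of Proposition 3.7.* Apply Theorem 3.3 to $W$ and $\tilde W$ in $H^{m+N}$, using (8.2). Then combine the result with (3.2). ∎

## Appendix A: Estimates for the collision operator

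We have $\langle v'\rangle\le\langle v\rangle\langle v_*\rangle$ and $|v-v_*|\le\langle v\rangle+\langle v_*\rangle$. With $m'=\max(m,2)$, Minkowski's inequality and the product estimate $H^{m'}\cdot H^m\subset H^m$ give
$$\|Q(f,g)\|_{m,\ell}\le C\big(\|f\|_{m',\ell+1}\|g\|_{m,\ell}+\|f\|_{m',\ell}\|g\|_{m,\ell+1}\big).\tag{A.1}$$

The next two lemmas are variants of classical estimates of Grad, Caflisch and Povzner.

**Lemma A.1.** *The space $M_\circ\mathcal G$ is stable under $Q$, and $L=2Q(M_\circ,\cdot)$ is a bijection on $M_\circ\mathcal G\cap\ker\mathsf m$.*

*Proof.* A function belongs to $M_\circ\mathcal G$ exactly when all its derivatives are $O(M_\circ^q)$ for every $q<1$. Since $Q$ commutes with translations, it obeys the Leibniz rule. The identity $M_\circ'M_{\circ*}'=M_\circ M_{\circ*}$, where primes denote post-collisional values, then gives the first claim.

For the second, let $\frac12<q<1$. We first show that, for $g\in L^2(M_\circ^{-1}dv)$,
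$$|Lg|\le M_\circ^q\quad\Longrightarrow\quad|g|\le C_q\big(1+|\mathsf m(g)|\big)M_\circ^q.\tag{A.2}$$
Put $\mathbf g=g/\sqrt{M_\circ}$. The spectral gap bounds $\mathbf g$ in $L^2$. The identity $\nu\mathbf g=\mathbf K\mathbf g-\mathbf L\mathbf g$ and (2.3) then bound it in $L^\infty$.

Let $a=\frac q2-\frac14<\frac14$ and $\omega_n=\min(e^{a|v|^2},n)$. We have
$$\frac{\omega_n(v)}{\omega_n(w)}\le e^{a||v|^2-|w|^2|},\qquad 2\big||v|^2-|w|^2\big|\le|v-w|^2+\frac{(|v|^2-|w|^2)^2}{|v-w|^2}.$$
So (2.3) gives $\int|\mathbf k(v,w)|\,\omega_n(v)/\omega_n(w)\,dw\le C_a$, uniformly in $v$ and $n$. Consequently
$$\omega_n|\mathbf g|\le C_a\nu^{-1}|\omega_n\mathbf g|_{L^\infty}+C .$$
Where $\nu\ge2C_a$, the first term is absorbed. The remaining set of velocities is bounded, and there we use the $L^\infty$ bound. Letting $n\to\infty$ proves (A.2).

Now let $r\in M_\circ\mathcal G\cap\ker\mathsf m$. By the spectral gap, $Lg=r$ has a unique solution in $L^2(M_\circ^{-1}dv)$ with $\mathsf m(g)=0$. By (A.2), it is $O(M_\circ^q)$ for every $q<1$.

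For a translation $\tau_h$ and the difference quotient $\delta_h=(\tau_h-1)/|h|$,
$$L\delta_hg=\delta_hr-2Q(\delta_hM_\circ,\tau_hg).$$
For $|h|\le1$, the right side is uniformly $O(M_\circ^q)$ and $\mathsf m(\delta_hg)$ is bounded. So (A.2) gives $\partial g=O(M_\circ^q)$, and $L\partial g=\partial r-2Q(\partial M_\circ,g)$. Repeating the argument bounds all derivatives. ∎

**Lemma A.2.** *Given $\Omega$, there are $\nu_0>0$ and $\ell_0$ such that, for each $\ell\ge\ell_0$, there is $\varrho$ with the following property. For every $W:\mathbb T^3\to\Omega$, we have $\nu_W\ge\nu_0\langle v\rangle$ and*
$$\|K_W(1_{|v|>\varrho}h)\|_{0,\ell}\le\frac{\nu_0}4\|h\|_{0,\ell+1},\qquad\big|M_W^{-1/2}K_W(1_{|v|\le\varrho}h)\big|_{L^2_{x,v}}\le C\|h\|_{0,0}.$$

*Proof.* The bound on $\nu_W$ is immediate. By (2.3), $\sup_w|\mathbf k_W(\cdot,w)|_{L^2_v}\le C$. Since $M_W^{-1/2}$ is bounded for $|v|\le\varrho$, Minkowski's inequality gives the last estimate.

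Choose a Gaussian $\bar M\ge M_W$ for all $W\in\Omega$, and put $H(v)=|h(\cdot,v)|_{L^2}$. Then
$$|K_Wh(\cdot,v)|_{L^2}\le2Q^+(\bar M,H)+\bar M\int|v-v_*|H_*\,dv_* .$$
Let $\mathsf E=\langle v\rangle^2+\langle v_*\rangle^2$. We have $\langle v'\rangle^2\le\mathsf E\,(1+|\cos\vartheta|)/2$, where $\vartheta$ is the angle between $\sigma$ and $v+v_*$. The same holds for $v'_*$. Therefore
$$\int\big(\langle v'\rangle^\ell+\langle v'_*\rangle^\ell\big)d\sigma\le\frac8{\ell+2}\mathsf E^{\ell/2}\le\frac{16}{\ell+2}\langle v\rangle^\ell+C_\ell\langle v_*\rangle^\ell .$$
The weak form of $Q^+$ now gives
$$\|K_Wh\|_{0,\ell}\le\frac{C_1}\ell\|h\|_{0,\ell+1}+C_\ell\|h\|_{0,1},$$
with $C_1$ independent of $\ell$. Apply this to $1_{|v|>\varrho}h$, and choose first $\ell_0$ and then $\varrho$ large. ∎
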